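\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathfrak{M}}
\newtheorem{thm}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{cas}{Case}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\begin{document}

\title{The Calder\'on Commutators along a Lipschitz Vector Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Calder\'on's commutators of all orders, and the Cauchy integral, are bounded on $L^2$ when they are taken along short segments of a Lipschitz vector field in the plane. The main step shows that, for any measurable field, the maximal function controls the Calder\'on--Zygmund operators along the field on a single frequency band.
\end{abstract}
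\maketitle

\section{Introduction}

The theory of the Hilbert transform has been extended in two quite different directions. In the first, the integration is carried out along a curve:
\begin{equation}\label{eq1.1}
Hf(x)\equiv p.v.\int f(x-\gamma(x,t))\frac{dt}{t}.
\end{equation}
This began with the work of Fabes \cite{F}, and led to a general theorem for smooth families of curves satisfying a curvature condition \cite{CNSW}. In the second, one stays on the line but multiplies the kernel by a function of the difference quotient of a Lipschitz function. This gives the commutators of Calder\'on \cite{C} and the Cauchy integral on Lipschitz curves \cite{CMM}, \cite{CDM}. Carbery, Hofmann and Wright \cite{CHW} combined the two. They proved that the first commutator along a parabola is bounded on $L^2$, and left open the commutators of higher order. Their proof depends on a smoothing estimate which comes from curvature. Smoothness and curvature are also assumed in Greenblatt's later $T(1)$ theorem for singular Radon transforms \cite{G}.

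The basic case of \eqref{eq1.1} in which neither is available is $\gamma(x,t)=tv(x)$, where $v:\R^2\to S^1$ is Lipschitz and $t$ is small. Here the boundedness of $H$ and of the corresponding maximal function were conjectures of Stein and of Zygmund. They were known for analytic fields \cite{B}, \cite{SS}, and $H$ had been treated for fields depending on one variable \cite{CSWW}, \cite{BT}. Lacey and Li \cite{LL1}, \cite{LL2} proved estimates on a single frequency annulus, and a conditional theorem for $C^{1+\epsilon}$ fields. Both conjectures were settled in 2026. The $L^2$ bound for $H$ is proved in \cite{OA}. The preprint \cite{Z}, which also treats directional Hilbert transforms, proves that there are absolute constants $c,C>0$ such that
\begin{equation}\label{eq1.2}
\Big\|\sup_{0<r\leq R}\frac1{2r}\int_{-r}^r|f(x-tv(x))|\,dt\Big\|_{L^2(dx)}\leq C\|f\|_2
\end{equation}
for every Lipschitz $v:\R^2\to S^1$ and every $R$ with $R\Lip(v)\leq c$.

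In this paper we carry the whole of Calder\'on's theory over to that setting. Given a Lipschitz map $A:\R^2\to\R^d$ and $F\in C^\infty(\R^d)$, we set
\begin{equation}\label{eq1.3}
T^v_Af(x)\equiv\int_{\epsilon<|t|<R}F\left(\frac{A(x)-A(x-tv(x))}{t}\right)f(x-tv(x))\frac{dt}{t}.
\end{equation}
If $v$ is a constant $\sigma$, this operator is bounded by \cite{CMM}, \cite{CDM}. The method of rotations integrates the function $T_A^\sigma f(x)$ over $\sigma$, whereas we must restrict it to the graph $\sigma=v(x)$. There is no smoothing estimate. Moreover, in contrast to the case of $H$, the kernel changes from line to line and is not of convolution type. Our main result is as follows.

\begin{thm}\label{t1}
There is an absolute constant $c_0>0$ with the following property. Let $v:\R^2\to S^1$ and $A:\R^2\to\R^d$ be Lipschitz, let $F\in C^\infty(\R^d)$, and suppose that $0<\epsilon<R$ and $R\Lip(v)\leq c_0$. Then $T_A^v$ is bounded on $L^2(\R^2)$, with a bound depending only on $F$ and $\Lip(A)$.
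\end{thm}

\begin{rems}
\hspace*{.2in}
\begin{itemize}
\item[(1)] If $\Lip(A)\leq1$ and $F$ is supported in $|\zeta|\leq2$, the bound is $C_d\|F\|_{C^N}$ with $N=N(d)$. Cutting off $\zeta^k$ between $|\zeta|=1$ and $|\zeta|=1+1/k$, we find that the $k$-th commutator along $v$ has norm at most $Ck^N\Lip(A)^k$. To our knowledge this is new even for $k=1$. The hypothesis on $A$ is necessary, as one sees from constant fields and the converse of Calder\'on's theorem. The case $F\equiv1$ is Stein's conjecture.

\item[(2)] Let $A$ be a bi-Lipschitz map of $\mathbb{C}$. For $z=A(x)$, let $\Gamma_z$ be the curve $t\mapsto A(x-tv(x))$, $\epsilon<|t|<R$. Then the Cauchy integral
$$f\mapsto\int_{\Gamma_z}\frac{f(\zeta)}{\zeta-z}\,d\zeta$$
is bounded on $L^2(\mathbb{C})$, uniformly in $\epsilon$. To see this, take $F(\zeta)=1/\zeta$ on a suitable annulus and apply Theorem~\ref{t1} to $(f\circ A)\partial_iA$, $i=1,2$. In this form, therefore, Stein's conjecture survives a bi-Lipschitz deformation of the plane.

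\item[(3)] The map $x\mapsto(x_1,x_2-x_1^2)$ straightens the parabolas $x+(t,u(x)t+t^2)$. So our proof also gives local bounds for the commutators of all orders along these curves, when $u$ and $A$ are Lipschitz. We do not recover the larger parabolic class of functions $A$ allowed in \cite{CHW}, and we do not treat $L^p$ for $p\neq2$.
\end{itemize}
\end{rems}

What replaces the smoothing estimate is a general principle, in which the field need only be measurable. We identify a non-vertical line with the affine function $\ell$ of which it is the graph, and write $f_\ell(s)\equiv f(s,\ell(s))$. For measurable $u:\R^2\to[-1,1]$, put
$$\ell_x(s)\equiv x_2+(s-x_1)u(x),\qquad M_{u,R}f(x)\equiv\sup_{0<r\leq R}\frac1{2r}\int_{x_1-r}^{x_1+r}|f_{\ell_x}(s)|\,ds.$$
Call a kernel $k$ on $\R$ \emph{standard} if $|k(s,s')|\leq|s-s'|^{-1}$, $|\nabla k(s,s')|\leq|s-s'|^{-2}$, and all its truncations have norm at most one on $L^2(\R)$. Suppose that each line $\ell$ with slope in $[-3,3]$ carries a standard kernel $k_\ell$, continuous in $\ell$, and that
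\begin{equation}\label{eq1.4}
|k_\ell(s,s')-k_{\tilde\ell}(s,s')|\leq\frac{|\ell(s')-\tilde\ell(s')|}{|s-s'|^2}\qquad\text{if }\ell(s)=\tilde\ell(s).
\end{equation}
Define
$$T^{\epsilon,R}f(x)\equiv\int_{\epsilon<|s-x_1|<R}k_{\ell_x}(x_1,s)f_{\ell_x}(s)\,ds.$$
We write $\varphi_w\equiv w^{-1}\varphi(\cdot/w)$, and $*$ always denotes convolution in $x_2$.

\begin{thm}\label{t2}
Let $\varphi\in C^1(\R)$ be real and supported in $[-1,1]$, with $\int\varphi=0$ and $|\varphi'|\leq1$. If $0<w\leq\epsilon<R$, then
$$\|T^{\epsilon,R}(\varphi_w*f)\|_2\leq C\|M_{u,2^{10}R}\|_{L^2\to L^2}\|f\|_2,$$
where $C$ is an absolute constant.
\end{thm}

The closest earlier statement is the conditional theorem of \cite{LL2}. That theorem concerns the kernel $1/t$, and assumes a Kakeya-type maximal inequality on $L^p$ for some $p<2$. Theorem~\ref{t2} assumes nothing below $L^2$, and this is what allows us to use \eqref{eq1.2}. The inequality \eqref{eq1.2} is the only recent result that we quote without proof, and Theorem~\ref{t2} does not depend on it.

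In Section 2 we reduce Theorem~\ref{t1} to an estimate which follows from Theorem~\ref{t2}. For $H$, a reduction of this kind is due to Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ}. In Section 3 we prove Theorem~\ref{t2}, subject to two claims which are established in Section 4.

\section{Proof of Theorem~\ref{t1}}

After a dilation we have $R=c_0$ and $\Lip(v)\leq1$. We may also suppose that $\Lip(A)\leq1$ and that $F$ is supported in $|\zeta|\leq2$. Since $T_A^v$ is local, it suffices to estimate $T_A^vf$ on one square of side $c_0$. After a rotation, $v=(1,u)/\sqrt{1+u^2}$ on this square, where $u$ extends to $\R^2$ with
\begin{equation}\label{eq2.1}
|u|\leq1,\qquad\Lip(u)\leq2.
\end{equation}
By \eqref{eq1.2} we can fix $c_0\leq1/100$ so that
\begin{equation}\label{eq2.2}
\|M_{u,2^{10}c_0}\|_{L^2\to L^2}\leq C
\end{equation}
for all such $u$.

In \eqref{eq1.3} we replace $t$ by $-t\sqrt{1+u^2}$. Restoring the limits of integration gives an error at most $C\|F\|_\infty M_{u,c_0}f$. The amplitude becomes the function $F(\zeta/\sqrt{1+\sigma^2})$, evaluated at the difference quotient $(\zeta,\sigma)$ of the Lipschitz map $x\mapsto(A(x),x_2)$. We cut this function off outside $|\sigma|\leq1$ and write it as a Fourier integral. This reduces matters to the operator
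$$S^\epsilon\equiv\int_{\epsilon<|t|<c_0}e_t^*U_te_t\frac{dt}t,$$
where
$$U_tf(x)\equiv f(x_1+t,x_2+tu(x)),\qquad e_tf\equiv e^{ib/t}f,$$
and $b$ is real with $\Lip(b)\leq L$, $L\geq1$. Theorem~\ref{t1} and Remark (1) will follow if we show that
\begin{equation}\label{eq2.3}
\|S^\epsilon\|_{L^2\to L^2}\leq CL^N
\end{equation}
for an absolute $N$, whose value may change from line to line. By approximation and Fatou's lemma, we may take $u$ and $b$ smooth. Note that $\|U_t\|\leq2$, since $1+t\partial_2u\geq1/2$.

The operator $S^\epsilon$ has the form $T^{\epsilon,c_0}$, with
\begin{equation}\label{eq2.4}
k_\ell(s,s')=\frac1{s'-s}\exp\left(i\frac{b_\ell(s')-b_\ell(s)}{s'-s}\right).
\end{equation}
By \cite{CMM}, \cite{CDM}, the truncations of $k_\ell$ have norm at most $C(1+\Lip(b_\ell))^N$ on $L^2(\R)$. Thus, for slopes in $[-3,3]$, the kernels $k_\ell/(CL^N)$ are standard and satisfy \eqref{eq1.4}.

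Choose a real, even Schwartz function $\phi$ such that $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-2,2]$. Let $P_wf\equiv\phi_w*f$ and $Q_w\equiv-w\partial_wP_w$. Let $\tilde Q_w$ have multiplier $\tilde q(w\xi_2)$, where $\tilde q$ is real, even and smooth, equals $1$ for $1\leq|\xi|\leq2$, and is supported in $1/2\leq|\xi|\leq4$. Then $Q_w=\tilde Q_wQ_w$. Inserting the identity
$$I=P_{|t|/4L}+\int_0^{|t|/4L}Q_w\frac{dw}w$$
between $U_t$ and $e_t$, we obtain a splitting $S^\epsilon=S_{\rm low}+S_{\rm high}$.

The first term is handled by the method of rotations. Let $S_\sigma$ be the operator $S^\epsilon$ for the constant slope $u\equiv\sigma$. A change of variable gives
$$S_{\rm low}f(x)=\int_\R4L\,\phi\big(4L(\sigma-u(x))\big)S_\sigma f(x)\,d\sigma.$$
Since $\|S_\sigma\|\leq C(L(1+|\sigma|))^N$, $|u|\leq1$ and $\phi$ decays rapidly, $S_{\rm low}$ satisfies \eqref{eq2.3}.

For the second term we have
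\begin{equation}\label{eq2.5}
\langle S_{\rm high}f,g\rangle=\iint\langle U_tQ_we_tf,e_tg\rangle\frac{dw}w\frac{dt}t,
\end{equation}
where the integral is over $\epsilon<|t|<c_0$, $0<4Lw<|t|$. We shall use the estimates
\begin{align}
\int_0^\infty\|[U_t,\tilde Q_w]^*g\|_2^2\frac{dw}w&\leq Ct^2\|g\|_2^2, & |t|&\leq c_0,\label{eq2.6}\\
\int_0^\infty\|[Q_w,e_{\tau w}]f\|_2^2\frac{dw}w&\leq C\frac{L^2}{\tau^2}\|f\|_2^2, & |\tau|&\geq4L,\label{eq2.7}\\
\|S^{\epsilon'}Q_w\|_{L^2\to L^2}&\leq CL^N, & \epsilon'&\geq w,\label{eq2.8}
\end{align}
together with \eqref{eq2.7} for $\tilde Q_w$ in place of $Q_w$.

Let us first deduce \eqref{eq2.3} from them. By \eqref{eq2.6} and Schwarz's inequality in $w$, we may replace the integrand in \eqref{eq2.5} by $\langle U_tQ_we_tf,\tilde Q_we_tg\rangle$, with an error at most $C\|f\|_2\|g\|_2$. Next we replace it by $\langle U_te_tQ_wf,e_t\tilde Q_wg\rangle$. To estimate the new error, put $t=\tau w$ and use Schwarz's inequality in $w$ with $\tau$ fixed. By \eqref{eq2.7} the error is at most
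$$C\|f\|_2\|g\|_2\int_{4L}^\infty\frac L\tau\frac{d\tau}\tau\leq C\|f\|_2\|g\|_2.$$
What remains is
$$\int_0^{c_0/4L}\big\langle S^{\max(\epsilon,4Lw)}Q_w\tilde Q_wf,\tilde Q_wg\big\rangle\frac{dw}w,$$
and by \eqref{eq2.8} and Plancherel's theorem its modulus is at most $CL^N\|f\|_2\|g\|_2$.

For \eqref{eq2.6} we follow \cite{OA}. Let $m$ be a Mikhlin multiplier operator in $x_2$. Up to a translation in $x_1$, which commutes with $m$, the operator $U_t$ is $Y_tf(x)\equiv f(x_1,x_2+tu(x))$. The function $a_t\equiv Y_t^{-1}u$ satisfies $|\partial_2a_t|\leq4$, and
$$\frac d{dt}\big(Y_tmY_t^{-1}\big)=Y_t[a_t,m]\partial_2Y_t^{-1}.$$
The commutator theorem of Calder\'on and Coifman--Meyer \cite{C}, \cite{CM} gives $\|[a,m]\partial_2\|\leq C\|\partial_2a\|_\infty$. Hence $\|[U_t,m]\|\leq C|t|$. Apply this to $m=\sum_j\pm\tilde Q_{2^js}$, average over the signs, and integrate over $1\leq s\leq2$. This proves \eqref{eq2.6}.

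In \eqref{eq2.7} we may freeze $x_1$ and work on $\R$. Let $\psi$ be the kernel of $Q_1$ or of $\tilde Q_1$. The kernel of $e_{\tau w}^*[Q_w,e_{\tau w}]$, or of its analogue, is
$$\Theta_w(y,y')=\psi_w(y-y')\big(e^{i(b(y')-b(y))/\tau w}-1\big),$$
and
$$|\Theta_w|+w|\partial_{y'}\Theta_w|\leq C\frac L{|\tau|}\frac w{(w+|y-y'|)^2}.$$
By the $T1$ theorem for square functions \cite{CJ}, it suffices to show that $|\Theta_w1(y)|^2dy\,dw/w$ is a Carleson measure of norm at most $CL^2/\tau^2$. The number $(b(y+w)-b(y))/\tau w$ has modulus at most $1/4$, so $\hat\psi$ vanishes there, as it does at $0$. Therefore
$$|\Theta_w1(y)|\leq\frac1{|\tau|}\int|\psi(z)||D_{z,w}(y)|\,dz,$$
where
$$D_{z,w}(y)\equiv w^{-1}\big[b(y+wz)-b(y)-z(b(y+w)-b(y))\big].$$
Now $D_{z,w}$ is the convolution of $b'$ with the $w$-dilate of a step function of mean zero, whose support and total variation are $O(1+|z|)$. By localization and Plancherel's theorem, $|D_{z,w}(y)|^2dy\,dw/w$ is a Carleson measure of norm at most $C(1+|z|)^CL^2$. Minkowski's inequality now gives \eqref{eq2.7}.

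Finally, \eqref{eq2.8} follows from Theorem~\ref{t2}. The kernel of $Q_1$ is $(y\phi(y))'$. Cutting $y\phi(y)$ into dyadic pieces, we get
$$Q_wf=C\sum_{m\geq0}2^{-m}\varphi^m_{2^mw}*f,$$
where each $\varphi^m$ is as in Theorem~\ref{t2}. For the $m$-th term, the part $|t|\leq2^mw$ of $S^{\epsilon'}$ has norm at most $Cm$, since $\|U_t\|\leq2$. The rest contributes at most $CL^N$, by Theorem~\ref{t2} and \eqref{eq2.2}. Summing in $m$ gives \eqref{eq2.8}.

\section{Proof of Theorem~\ref{t1} (continued): estimate \eqref{eq2.8}}

To justify \eqref{eq2.8} we must prove Theorem~\ref{t2}. We sort the lines $\ell_x$ by popularity, as in \cite{Fe}, \cite{LT} and \cite{LL1}. We also use an idea from Carleson's proof \cite{Ca}: a singular integral is small, outside a very small set, wherever the local Fourier coefficients are small.

We may assume that $f$ is continuous with compact support and that $\|f\|_2=1$. Write $M\equiv M_{u,2^{10}R}$, and let $\M$ be its norm, which we suppose finite. Put
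$$h\equiv\varphi_w*f,\qquad\tilde f(x)\equiv\frac1w\int_{-2w}^{2w}|f(x_1,x_2+y)|\,dy.$$
Then $\|\tilde f\|_2\leq4$, and for $|y|\leq w$,
\begin{equation}\label{eq3.1}
|h(x_1,x_2+y)|\leq\tilde f(x),\qquad|h(x_1,x_2+y)-h(x)|\leq\frac{|y|}w\tilde f(x).
\end{equation}

For an interval $I$, we denote by $KI$ the concentric interval $K$ times as long. We shall often use the fact that an affine function bounded by $1$ on $I$ is bounded by $K$ on $KI$, $K\geq1$. For a function $g$ on $\R$, we define the absolute and the weak average
$$\mu(g,I)\equiv\frac1{|I|}\int_I|g|,\qquad\alpha(g,I)\equiv\sup_\chi\frac1{|I|}\left|\int g\chi\right|.$$
The supremum is over the complex Lipschitz functions $\chi$ supported in $I$ with $|\chi'|\leq1/|I|$, which we call \emph{adapted} to $I$. Thus $\alpha\leq\mu$, $\alpha(1,I)=1/4$, and
\begin{equation}\label{eq3.2}
\alpha(g,I')\leq(|I|/|I'|)^2\alpha(g,I)\qquad\text{if }I'\subset I.
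\end{equation}

Let $\eta$ be even and smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put $\eta_j(t)\equiv\eta(2^jt)-\eta(2^{j+1}t)$, and for a standard kernel $k$ let
$$k^jg(s)\equiv\int\eta_j(s'-s)k(s,s')g(s')\,ds'.$$
With $\mathcal J\equiv\{j:\epsilon\leq2^{-j}\leq R\}$, we have
$$T^{\epsilon,R}h(x)=\sum_{j\in\mathcal J}k^j_{\ell_x}h_{\ell_x}(x_1)+O(M\tilde f(x)),$$
so it is enough to estimate the sum. Let $I_j(x)$ be the closed interval with center $x_1$ and length $2^{9-j}$, and set
$$\mu_j(x)\equiv\mu(\tilde f_{\ell_x},I_j(x)),\qquad\alpha_j(x)\equiv\alpha(h_{\ell_x},I_j(x)).$$
Then
\begin{equation}\label{eq3.3}
|k^j_{\ell_x}h_{\ell_x}(x_1)|\leq C\alpha_j(x)\leq C\mu_j(x).
\end{equation}

We first group the scales according to the size of the absolute averages. For $n\in\mathbb Z$, let $\mathcal J_n(x)$ be the set of $j\in\mathcal J$ such that
$$2^{n-1}<\max\{\mu_i(x):i\in\mathcal J,\ i\leq j\}\leq2^n.$$
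This is an interval of integers. The indices which lie in no $\mathcal J_n(x)$ contribute nothing, by \eqref{eq3.3}. Let $E_n\equiv\{x:\mathcal J_n(x)\neq\emptyset\}$. Since $M\tilde f>2^{n-1}$ on $E_n$,
\begin{equation}\label{eq3.4}
\sum_n4^n|E_n|\leq C\M^2.
\end{equation}

Next, fix $n$ and $0<\delta\leq1$. A \emph{tube} is a pair $(\ell,I)$, where $\ell$ is a line and $I$ is a closed interval whose length is a power of $2$ and at least $w$. Put
$$E_n(\ell,I)\equiv\{x\in E_n:x_1\in I,\ |\ell_x-\ell|\leq w\text{ on }I\}.$$
The tube is \emph{popular} if $|E_n(\ell,I)|\geq\delta w|I|$. In that case the slope of $\ell$ lies in $[-3,3]$. Select popular tubes one at a time, each as long as possible subject to the condition that the sets $E_n(\ell,I)$ be disjoint. The process stops, and yields a finite family $\mathcal T_{n,\delta}$ with
\begin{equation}\label{eq3.5}
\sum_{(\ell,I)\in\mathcal T_{n,\delta}}w|I|\leq\delta^{-1}|E_n|.
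\end{equation}
If $(\ell,I)$ is any popular tube, then $E_n(\ell,I)$ meets $E_n(\ell^*,I^*)$ for some selected tube with $|I^*|\geq|I|$. Hence
\begin{equation}\label{eq3.6}
I\subset3I^*,\qquad|\ell-\ell^*|\leq4w\text{ on }I.
\end{equation}
For $x\in E_n$ and $j\in\mathcal J$, we say that $(x,j)$ is \emph{$(n,\delta)$-covered} if there is a tube $(\ell^*,I^*)\in\mathcal T_{n,\delta}$ such that
\begin{equation}\label{eq3.7}
I_j(x)\subset3I^*,\qquad|\ell_x-\ell^*|\leq w/\delta\text{ on }I_j(x).
\end{equation}
This property persists when $j$ increases.

We need two facts. The first says that weak averages are rarely large at pairs which are not covered.

\begin{claim}\label{c1}
Let $\gamma>0$ and $0<\delta\leq1$. Let $Z_n$ be the set of $x\in E_n$ for which there is $j\in\mathcal J$ such that $\alpha_j(x)>\gamma2^n$ and $(x,j)$ is not $(n,\delta)$-covered. Then
$$\sum_n4^n|Z_n|\leq C\gamma^{-2}\delta^{1/9}\M^2.$$
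\end{claim}

The second is one-dimensional. Let $J_j(s)$ be the dyadic interval of length $2^{-j}$ which contains $s$.

\begin{claim}\label{c2}
Let $k$ be a standard kernel, $g\in L^1_{loc}(\R)$ and $0<\gamma\leq1$, and let $I$ be a dyadic interval. Call a dyadic interval $J\subset I$ good if $\mu(g,300J)\leq1$ and $\alpha(g,30J)\leq\gamma$. Let $k^\sharp g(s)$ be the supremum of $|\sum_{j=a}^bk^jg(s)|$ over all $a\leq b$ such that $J_a(s),\dots,J_b(s)$ are good, and $0$ if there are none. Then for $2\leq q<\infty$,
$$\int_I(k^\sharp g)^q\leq C_q\gamma^{q-2}|I|.$$
\end{claim}

Taking these for granted, we finish the proof of Theorem~\ref{t2}. For almost every $x\in E_n$, each of the sets $E_n(\ell_x,I_j(x))$, $j\in\mathcal J$, has positive measure. To see this, split $E_n$ into countably many pieces on which $(x,u(x))$ is nearly constant, and discard the null pieces. By \eqref{eq3.6}, $(x,j)$ is then $(n,2^{-m})$-covered for large $m$. Let $\mathcal J_{n,m}(x)$ be the set of $j\in\mathcal J_n(x)$ for which $m$ is the least nonnegative integer with this property. This is again an interval of integers. Put
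$$G_{n,m}(x)\equiv\Big|\sum_{j\in\mathcal J_{n,m}(x)}k^j_{\ell_x}h_{\ell_x}(x_1)\Big|.$$
It suffices to prove that
\begin{equation}\label{eq3.8}
\Big\|\sum_nG_{n,m}\Big\|_2\leq C(m+1)2^{-m/100}\M.
\end{equation}

Fix $m$ and let $\delta=2^{-m}$. Suppose that $\delta\leq\gamma\leq1$, and let $X\subset E_n$ be a set on which $\alpha_j(x)\leq\gamma2^n$ for all $j\in\mathcal J_{n,m}(x)$. We shall show that
\begin{equation}\label{eq3.9}
\int_XG_{n,m}^q\leq C_q\big((m+1)2^n\big)^q\gamma^{q-2}\delta^{-2}|E_n|.
\end{equation}

Let $x\in X$ and $\mathcal J_{n,m}(x)=[a,b]$. Choose $(\ell^*,I^*)$ as in \eqref{eq3.7} for $j=a$, and let $\ell$ be the line through $x$ parallel to $\ell^*$. Thus $\ell=\ell^*+y$ with $|y|\leq w/\delta$. By \eqref{eq3.3}, the indices $j<a+2m$ contribute at most $Cm\gamma2^n$ to $G_{n,m}(x)$. For $a+2m\leq j\leq b$, \eqref{eq3.7} gives
$$|\ell_x-\ell|\leq2^{a+m-j}w\leq\delta w\qquad\text{on }I_j(x).$$
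By \eqref{eq1.4}, \eqref{eq3.1} and the inequality $w\leq2^{-j}$, it follows that
$$|k^j_{\ell_x}h_{\ell_x}(x_1)-k^j_\ell h_\ell(x_1)|\leq C2^{a+m-j}2^n.$$
These errors sum to at most $C\delta2^n$. For the same $j$, \eqref{eq3.1} also gives
$$\mu(h_\ell,I_j(x))\leq2^n,\qquad\alpha(h_\ell,I_j(x))\leq(\gamma+\delta)2^n.$$
Now $300J_j(x_1)\subset I_j(x)$. By \eqref{eq3.2}, the intervals $J_j(x_1)$, $a+2m\leq j\leq b$, are therefore good for $g=h_\ell/(C2^n)$. They lie in one of the four dyadic intervals of length $|I^*|$ which cover $3I^*$. Consequently
$$G_{n,m}(x)\leq C(m+1)\gamma2^n+C2^nk_\ell^\sharp g(x_1).$$
Here $k_\ell$ and $g$ depend only on the selected tube and on $y$. We apply Claim~\ref{c2} on each line $\ell^*+y$, integrate over $|y|\leq w/\delta$, and sum over the tubes by \eqref{eq3.5}. This proves \eqref{eq3.9}.

To sum in $n$, we use the following observation. Suppose that $G_n\geq0$ vanishes outside $X_n$, and that $\int G_n^q\leq(\theta2^n)^qa_n$ with $q>2$. Then
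\begin{equation}\label{eq3.10}
\Big\|\sum_nG_n\Big\|_2^2\leq C_q\theta^2\sum_n4^n(|X_n|+a_n).
\end{equation}
Indeed,
$$G_n\leq\theta2^n\Big(\one_{X_n}+\sum_{i\geq0}2^{i+1}\one_{\{G_n>\theta2^{n+i}\}}\Big).$$
The $i$-th level set has measure at most $2^{-iq}a_n$, and $\|\sum2^n\one_{Y_n}\|_2^2\leq4\sum4^n|Y_n|$ for arbitrary sets $Y_n$. This gives \eqref{eq3.10}.

Now take $q=200$ and $\gamma=\delta^{1/36}$. If $m\geq1$, let $Z_n$ be the sets of Claim~\ref{c1} with $2\delta$ in place of $\delta$. If $m=0$, let $Z_n=E_n$. In both cases
$$\sum_n4^n|Z_n|\leq C\delta^{1/18}\M^2.$$
By the minimality of $m$, \eqref{eq3.9} applies to $X=E_n\setminus Z_n$. Since $\gamma^{q-2}\delta^{-2}\leq\gamma^{q/2}$, on these sets we may use \eqref{eq3.10} with $\theta=C(m+1)\gamma^{1/2}$ and $a_n=|E_n|$. On $X=Z_n$ we apply \eqref{eq3.9} with $1$ in place of $\gamma$, and then \eqref{eq3.10} with $\theta=C(m+1)\delta^{-3/q}$ and $a_n=\delta|E_n|$. In view of \eqref{eq3.4}, we obtain
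$$\Big\|\sum_nG_{n,m}\Big\|_2\leq C(m+1)\big(\delta^{1/72}+\delta^{1/36-3/200}\big)\M,$$
which implies \eqref{eq3.8}.

\section{Proof of Theorem~\ref{t1} (concluded): Claims~\ref{c1} and \ref{c2}}

Both proofs use the following form of the Whitney decomposition. Let $d$ be a $1$-Lipschitz function on $\R$ with a positive lower bound. The map $s\mapsto s+d(s)/2$ is an increasing bijection, so there are points $s_i$, $i\in\mathbb Z$, with $s_{i+1}=s_i+d_i/2$, where $d_i\equiv d(s_i)$. The intervals $[s_i,s_{i+1}]$ cover $\R$, and
\begin{equation}\label{eq4.1}
d_i/2\leq d\leq3d_i/2\qquad\text{on }[s_i,s_{i+1}].
\end{equation}

\begin{proof}[Proof of Claim~\ref{c1}]
For each $n$ and each $x\in Z_n$, choose measurably an index $j$ as in the claim. We regard $p=(n,x)$ as a point of the disjoint union of the $Z_n$, with Lebesgue measure $dp$, and write
$$\lambda_p\equiv2^n,\qquad\ell_p\equiv\ell_x,\qquad I_p\equiv I_j(x).$$

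We begin with a density estimate. For any $n$, any line $\ell_0$, any interval $I_0$ and any $K\geq1$, let $Z$ be the set of $p\in Z_n$ such that $I_p\subset I_0$ and $|\ell_p-\ell_0|\leq Kw$ on $I_p$. Then
\begin{equation}\label{eq4.2}
|Z|\leq CK^2\delta w|I_0|.
\end{equation}
Since $|Z|\leq2Kw|I_0|$, we may assume that $37K\delta\leq1$, and also that $Z\neq\emptyset$. Apply \eqref{eq4.1} to
$$d(s)\equiv\inf_{p=(n,x)\in Z}\big(|I_p|+|s-x_1|\big)\geq w.$$
Let $Z^i$ be the part of $Z$ on which $x_1\in[s_i,s_{i+1}]$. If $p\in Z^i$, then $d_i\leq2|I_p|\leq2|I_0|$. So the sum of the $d_i$ with $Z^i\neq\emptyset$ is at most $6|I_0|$.

Fix such an $i$. Let $I$ be centered at $s_i$, with length a power of $2$ in $[4d_i,8d_i)$. By the definition of $d_i$, there is $p'\in Z$ with $I_{p'}\subset I$. For $p\in Z^i$ we have $I\subset32I_p$, so that $|\ell_p-\ell_0|\leq32Kw$ on $I$. Hence $Z^i$ is covered by $CK^2$ sets $E_n(\ell,I)$ with $|\ell-\ell_0|\leq32Kw$ on $I$. None of these tubes is popular. For otherwise \eqref{eq3.6} would give a selected tube with $I_{p'}\subset3I^*$ and $|\ell_{p'}-\ell^*|\leq37Kw\leq w/\delta$ on $I_{p'}$, and the pair chosen for $p'$ would be covered. Thus $|Z^i|\leq CK^2\delta wd_i$, and \eqref{eq4.2} follows.

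We now use a $TT^*$ argument. Choose, measurably, functions $\chi_p$ adapted to $I_p$ such that
$$\omega_p(z)\equiv|I_p|^{-1}\chi_p(z_1)\varphi_w(\ell_p(z_1)-z_2)$$
satisfies $\operatorname{Re}\int f\omega_p>\gamma\lambda_p$. Put $\Omega\equiv\int\lambda_p\omega_p\,dp$ and $V^2\equiv\sum4^n|Z_n|$, which is finite by \eqref{eq3.4}. Then $\gamma V^2\leq\|\Omega\|_2$, so it suffices to prove that
\begin{equation}\label{eq4.3}
\|\Omega\|_2^2\leq C\delta^{1/9}\M^2V^2.
\end{equation}
For $K\geq1$ let
$$\Pi_p^K\equiv\{z:z_1\in3I_p,\ |z_2-\ell_p(z_1)|\leq Kw\},\qquad\Phi_K\equiv\int\frac{\lambda_p\one_{\Pi^K_p}}{Kw|I_p|}\,dp.$$
Let $g\geq0$, and let $g^K$ be its average over vertical segments of half-length $Kw$. For $p=(n,x)$, the mean of $g$ over $\Pi_p^K$ is at most $Mg^K(x)$. By duality,
\begin{equation}\label{eq4.4}
\|\Phi_K\|_2\leq C\M\Big\|\sum_n2^n\one_{Z_n}\Big\|_2\leq C\M V,
\end{equation}
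uniformly in $K$.

Set $\Lambda\equiv4\delta^{-1/9}$ and expand $\|\Omega\|_2^2$. By symmetry we need only consider pairs $p,p'$ with $|I_{p'}|\leq|I_p|$ and $\langle\omega_p,\omega_{p'}\rangle\neq0$. We have
\begin{equation}\label{eq4.5}
\langle\omega_p,\omega_{p'}\rangle=\frac1{|I_p||I_{p'}|}\int\chi_p(s)\overline{\chi_{p'}(s)}\,\zeta_w(\ell_p(s)-\ell_{p'}(s))\,ds,
\end{equation}
where $\zeta$, the autocorrelation of $\varphi$, has mean zero and is supported in $[-2,2]$. In particular, $|\ell_p-\ell_{p'}|\leq2w$ at some point of $I_p\cap I_{p'}$. Let $\rho$ be the modulus of the difference of the two slopes.

\begin{cas} $\rho>\Lambda w/|I_{p'}|$.\end{cas}

Since $\zeta$ has mean zero and $|(\chi_p\overline{\chi_{p'}})'|\leq1/|I_{p'}|$, \eqref{eq4.5} gives
$$|\langle\omega_p,\omega_{p'}\rangle|\leq\frac C{\Lambda\rho|I_p||I_{p'}|}.$$
The lines cross above a point $s_0$ within $2w/\rho$ of $I_p\cap I_{p'}$. As $\Lambda\geq4$, the set $\Pi_p^1\cap\Pi_{p'}^1$ contains the parallelogram $|z_1-s_0|\leq w/2\rho$, $|z_2-\ell_p(z_1)|\leq w/2$, whose area is $w^2/\rho$. The pairs in this case therefore contribute at most
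$$C\Lambda^{-1}\|\Phi_1\|_2^2\leq C\Lambda^{-1}\M^2V^2.$$

\begin{cas} $\rho\leq\Lambda w/|I_{p'}|$.\end{cas}

Write $p'\prec p$ if $I_{p'}\subset3I_p$ and $|\ell_p-\ell_{p'}|\leq2\Lambda w$ on $I_{p'}$. The pairs in this case satisfy $p'\prec p$, and $|\langle\omega_p,\omega_{p'}\rangle|\leq C/(w|I_p|)$ by \eqref{eq4.5}. So they contribute at most
$$C\int\lambda_{p'}D(p')\,dp',\qquad\text{where}\quad D(p')\equiv\int_{\{p:\,p'\prec p\}}\frac{\lambda_p}{w|I_p|}\,dp.$$
It is immediate from the definitions that
\begin{equation}\label{eq4.6}
D(p')\leq5\Lambda\Phi_{5\Lambda}(z)\qquad\text{if }z_1\in I_{p'},\ |z_2-\ell_{p'}(z_1)|\leq3\Lambda w.
\end{equation}
Let $Z_n'\equiv\{p'\in Z_n:D(p')>2^n/\Lambda\}$. For $p'=(n,x)\in Z_n'$ we use \eqref{eq4.6} with $z=x$. By \eqref{eq4.4},
\begin{equation}\label{eq4.7}
\int\lambda_{p'}D(p')\,dp'\leq\Lambda^{-1}V^2+C\Lambda\M V\Big(\sum_n4^n|Z_n'|\Big)^{1/2}.
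\end{equation}

It remains to estimate $|Z_n'|$. Say that $p',p''\in Z_n'$ \emph{conflict} if $I_{p'}$ meets $I_{p''}$ and there is $p$ with $p'\prec p$ and $p''\prec p$. Taking the longest intervals first, select a maximal family $\mathcal P_n\subset Z_n'$ in which no two elements conflict. Let $O_n\equiv\{\Phi_{5\Lambda}>2^n/(5\Lambda^2)\}$. If $p'\in\mathcal P_n$ and $p'\prec p$, the part of $\Pi_p^1$ above $I_{p'}$ lies in $O_n$, by \eqref{eq4.6}. For fixed $p$ these parts are disjoint. Hence
$$\frac{2^n}\Lambda\sum_{p'\in\mathcal P_n}w|I_{p'}|\leq\sum_{p'\in\mathcal P_n}D(p')w|I_{p'}|\leq\int\lambda_p\frac{|\Pi_p^1\cap O_n|}{w|I_p|}\,dp=\int_{O_n}\Phi_1.$$
This holds at every stage of the selection, which therefore stops.

Each $p''\in Z_n'$ conflicts with some $p'\in\mathcal P_n$ for which $|I_{p'}|\geq|I_{p''}|$. Then $I_{p''}\subset3I_{p'}$, and $|\ell_{p''}-\ell_{p'}|\leq8\Lambda w$ on $I_{p''}$. By \eqref{eq4.2},
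$$|Z_n'|\leq C\Lambda^2\delta\sum_{p'\in\mathcal P_n}w|I_{p'}|\leq C\Lambda^3\delta2^{-n}\int_{O_n}\Phi_1.$$
Since $\sum_n2^n\one_{O_n}\leq10\Lambda^2\Phi_{5\Lambda}$, it follows from \eqref{eq4.4} that
$$\sum_n4^n|Z_n'|\leq C\Lambda^5\delta\int\Phi_{5\Lambda}\Phi_1\leq C\Lambda^5\delta\M^2V^2.$$

We insert this in \eqref{eq4.7} and add the two cases. As $\M\geq1$, we get
$$\|\Omega\|_2^2\leq C\big(\Lambda^{-1}+\Lambda^{7/2}\delta^{1/2}\big)\M^2V^2,$$
which is \eqref{eq4.3}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{c2}]
We use stopping times in the manner of the corona construction of \cite{DS}. By monotone convergence, we may restrict attention to finitely many generations of dyadic subintervals of $I$. A \emph{tree} is a family of these which has a largest element $J_0$, its top, and which contains with each $J$ all the dyadic intervals between $J$ and $J_0$.

We first show that on a tree of small weak averages, $g$ is close to a small bounded function. Let $\kappa$ be $3$ or $30$, and suppose that $\alpha(g,10\kappa J)\leq B$ for all $J$ in a tree $\mathcal S$ with top $J_0$. Then there are a function $\tilde g$ supported in $10\kappa J_0$, and numbers $\beta_J\geq0$, such that
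\begin{gather}
|\tilde g|\leq CB,\qquad\alpha(g-\tilde g,\kappa J)\leq CB\beta_J\quad\text{for }J\in\mathcal S,\label{eq4.8}\\
\sum_{J\subset J'}\beta_J|J|\leq C|J'|\quad\text{for every dyadic }J'.\label{eq4.9}
\end{gather}

To prove this, apply \eqref{eq4.1} to $d(s)\equiv\min_{J\in\mathcal S}(|J|+\dist(s,J))$. Let $\{\chi_i\}$ be the piecewise linear partition of unity with nodes $s_i$, so that $\chi_i$ is supported in $W_i\equiv[s_{i-1},s_{i+1}]$. By \eqref{eq4.1}, both halves of $W_i$ have length between $d_i/3$ and $d_i$, and $|W_i|\leq\frac32d_i\leq\frac92\min_{W_i}d$. If $W_i$ meets $\kappa J$ for some $J\in\mathcal S$, it follows that $W_i\subset10\kappa J$.

Suppose that $W_i$ meets $\kappa J_0$. Take an interval which attains the minimum defining $d_i$, and let $J$ be the largest member of $\mathcal S$ which contains it and has $|J|\leq d_i$. Either $J=J_0$, or else $d_i<2|J|$ and $W_i\subset9J$. In both cases $W_i\subset10\kappa J$ and $|J|\leq2|W_i|$, so that $\alpha(g,W_i)\leq CB$ by \eqref{eq3.2}. For these $i$ put $c_i\equiv\int g\chi_i/\int\chi_i$, and let $\tilde g\equiv\sum c_i\chi_i$. Then $|\tilde g|\leq CB$. If $J\in\mathcal S$ and $\chi$ is adapted to $\kappa J$, then
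$$\int(g-\tilde g)\chi=\sum_{W_i\cap\kappa J\neq\emptyset}\int(g-c_i)\chi_i(\chi-\chi(s_i)).$$
The function $\chi_i(\chi-\chi(s_i))$ is supported in $W_i$ and has derivative $O(1/|J|)$. So the $i$-th term is $O(B|W_i|^2/|J|)$, and \eqref{eq4.8} holds with
$$\beta_J\equiv|J|^{-2}\sum_{W_i\subset10\kappa J}|W_i|^2.$$
For fixed $i$, the sum of $1/|J|$ over all dyadic $J$ with $W_i\subset10\kappa J$ is $O(1/|W_i|)$. This gives \eqref{eq4.9}.

Suppose now that $\alpha(g,30J)\leq6\gamma$ throughout $\mathcal S$, and take $\kappa=3$. If $J_a(s),\dots,J_b(s)\in\mathcal S$, then \eqref{eq4.8} gives
$$\Big|\sum_{j=a}^bk^jg(s)\Big|\leq Ck_*\tilde g(s)+C\gamma\sum_{J\subset J_0}\beta_J\one_J(s),$$
where $k_*$ is the maximal singular integral with kernel $k$. We use the $L^q$ boundedness of $k_*$ for the first term, and \eqref{eq4.9} with the John--Nirenberg inequality for the second. The $q$-th power of the right side thus has integral at most $C_q\gamma^q|J_0|$.

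It therefore suffices to find trees on which $\alpha(g,30J)\leq6\gamma$, such that every chain $J_a(s),\dots,J_b(s)$ of good intervals lies in one of them, and such that the tops have total length at most $C\gamma^{-2}|I|$.

We shall use the following procedure twice. Suppose we are given a condition which all good intervals satisfy. Take a maximal good interval not yet used, and form the largest tree with this top on which the condition holds. Repeat until all good intervals are used. The trees are disjoint, and every chain of good intervals lies in one of them. The \emph{stopping intervals} of a tree are those children of its members at which the condition fails. A top which is contained in an earlier top lies in a stopping interval of the nearest such tree.

We first use the condition $\mu(g,300J)\leq1200$. A top $J_0$ is good, so $\int_{300J_0}|g|\leq300|J_0|$. By the weak type $(1,1)$ inequality for the uncentered maximal function, the stopping intervals of its tree have total length at most $|J_0|/2$. Hence the tops have total length at most $2|I|$.

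Fix one of these trees $\mathcal S$, with top $J_0$. Considering only intervals of $\mathcal S$, apply the procedure again with the condition $\alpha(g,30J)\leq6\gamma$. We need only show that the new tops have total length at most $C\gamma^{-2}|J_0|$.

Let $\tilde g$ be given by \eqref{eq4.8} for $\mathcal S$, with $\kappa=30$ and $B=1200$. Thus $\|\tilde g\|_2^2\leq C|J_0|$. Let $\tilde g_J$ be its mean over $J$. Define \emph{jump intervals} as follows. The first is $J_0$. If $J'$ is a jump interval, so are the maximal dyadic $J\subset J'$ with $|\tilde g_J-\tilde g_{J'}|>\gamma$. Call $J\in\mathcal S$ \emph{marked} if
\begin{itemize}
\item[(i)] $\alpha(g-\tilde g,30J)>\gamma$, or
\item[(ii)] $\alpha(\tilde g-\tilde g_J,30J)>\gamma$, or
\item[(iii)] $J$ is a jump interval.
\end{itemize}
The marked intervals have total length at most $C\gamma^{-2}|J_0|$. For (i) this follows from \eqref{eq4.8} and \eqref{eq4.9}, and for (iii) from the orthogonality of martingale differences. For (ii), let $G$ be a primitive of $\tilde g$. Integration by parts gives
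$$\alpha(\tilde g-\tilde g_J,30J)\leq Co_J,\qquad o_J\equiv|J|^{-1}\inf_{\ell\text{ affine}}\ \sup_{30J}|G-\ell|.$$
By Dorronsoro's theorem on the line \cite{D}, $\sum_Jo_J^2|J|\leq C\|G'\|_2^2$, which gives the assertion for (ii).

Now let $J'$ be the top of a new tree, and let $J\in\mathcal S$ be one of its stopping intervals. Then some dyadic interval between $J$ and $J'$, these two included, is marked. For otherwise
$$|\tilde g_{J'}|=4\alpha(\tilde g_{J'},30J')\leq12\gamma,\qquad|\tilde g_J-\tilde g_{J'}|\leq2\gamma,$$
so that $\alpha(g,30J)\leq2\gamma+\frac{14}4\gamma<6\gamma$, which is false. Thus the stopping intervals of each new tree are covered by marked intervals which are members or stopping intervals of that tree. An interval is a member of at most one new tree, and a stopping interval of at most one. The total length of the new tops is therefore at most $|J_0|$ plus twice that of the marked intervals, as required.
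\end{proof}

This completes the proof of Theorem~\ref{t2}, and with it that of Theorem~\ref{t1}.

\end{document}
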